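\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\St}{\mathcal S}
\newcommand{\Core}{\mathsf{Core}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ep}{\varepsilon}

\title{The distance exponent for Liouville first passage percolation\\ is of order $1/\xi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{Liouville first passage percolation (LFPP)}, the length of a lattice path is the sum of $e^{\xi h}$ over its vertices, where $h$ is a planar discrete Gaussian free field. The distance across an annulus of size $N$ is $N^{\xi Q(\xi)+o(1)}$. Ding, Gwynne and Sep\'ulveda proved that $Q(\xi)>0$, with a lower bound which is exponentially small in $\xi$. We replace this by a polynomial lower bound and prove a matching upper bound: for $\xi\ge1$, the exponent $\xi Q(\xi)$ lies between two universal constant multiples of $1/\xi$. The lower bound comes from an estimate for the entropy of the length measure on a geodesic. The upper bound comes from iterating level lines of the field.
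\end{abstract}

\section{Introduction}

\subsection{Main result}

Write $B(z,r)=\{w\in\Z^2:|w-z|_\infty\le r\}$. Let $h_n$ be the zero-boundary discrete Gaussian free field (GFF) on $B(0,2^n)$, whose covariance is $\pi/2$ times the Green's function of simple random walk killed at the boundary. Given $\xi>0$, the \emph{LFPP length} of a nearest-neighbor path $P$ is $\sum_j e^{\xi h_n(P(j))}$. Put
\[
\A_n:=B(0,2^{n-1/2})\setminus B(0,2^{n-1}),
\]
and let $\mathsf D_n$ be the least LFPP length of a path from the inner boundary of $\A_n$ to its outer boundary. By~\cite[Lemma 2.11]{DG-tight} (see also~\cite[Section 1.2]{DGS}), there is a number $Q(\xi)$ such that
\begin{equation}\label{eq-Q}
n^{-1}\log_2\mathsf D_n\longrightarrow \xi Q(\xi)\qquad\text{in probability.}
\end{equation}
The same non-increasing function $Q$ governs continuum LFPP~\cite[Proposition 1.1]{DG-tight}. We determine its order of magnitude for large $\xi$.

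\begin{thm}\label{thm-main}
There are universal constants $c,C>0$ such that for every $\xi\ge1$,
\begin{equation}\label{eq-main}
c\,\xi^{-2}\le Q(\xi)\le C\xi^{-2}.
\end{equation}
Equivalently, after changing $c$ and $C$, for every $\xi\ge1$ we have
\[
\lim_{n\to\infty}\PP\big[e^{cn/\xi}\le\mathsf D_n\le e^{Cn/\xi}\big]=1 .
\]
\end{thm}

\subsection{Background and significance}

The closest earlier result is that of Ding, Gwynne and Sep\'ulveda~\cite[Theorem 1.1]{DGS}, which gives $Q(\xi)\ge c_0\xi^{-1}e^{-c_1\xi}$. The positivity of $Q$ is an input to the construction of the Liouville quantum gravity (LQG) metric for all $\xi>0$ in~\cite{DG-tight,Pf,DG-unique}. To our knowledge, this exponential lower bound had not been improved for large $\xi$, and the best upper bound was $Q(\xi)=O(1/\xi)$; see Gwynne and Pfeffer~\cite{GP}. Other quantitative results concern different ranges of the parameter. For instance, Ding and Goswami~\cite{DGos} treat small $\xi$, and the recent improvement of the bounds of~\cite{GP} by Cardoso-Perell\'o and Contreras-Hip~\cite{CC} concerns the subcritical phase $Q>2$.

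Theorem~\ref{thm-main} improves both of the large-$\xi$ bounds and closes the gap between them up to a constant factor. In particular, the distance exponent $\xi Q(\xi)$ tends to zero, but only polynomially fast. LFPP with parameter $\xi$ corresponds to LQG with matter central charge $\mathbf c_{\mathrm M}=25-6Q(\xi)^2$, so the theorem says that
\[
\xi\asymp Q^{-1/2}\asymp(25-\mathbf c_{\mathrm M})^{-1/4}\qquad\text{as }\mathbf c_{\mathrm M}\uparrow25 .
\]
Any exact formula for $Q(\xi)$ has to respect this relation. We do not prove that $\xi^2Q(\xi)$ converges, and we make no attempt to optimize the constants.

\subsection{Outline of the proof}

When $\xi$ is large, nearly all of the length of a path is spent at its highest passes. Two passes contribute comparable amounts only if their heights differ by $O(1/\xi)$. Near a given pass, such a tie should occur about once in every $\xi$ dyadic scales. The distance should therefore double once in every $\xi$ scales or so.

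Section~\ref{sec-circuits} collects estimates for level set circuits, starting from the percolation estimate of~\cite{DGS}. In Section~\ref{sec-lower} we prove the lower bound. We create ties by adding bump functions to the field, and deduce that the length measure on a coarse-grained geodesic gains entropy at least of order $1/\xi$ per scale. After a large multiple of $\xi^2$ scales, this increases the distance by a factor $e^{L\xi}$ with $L$ large. That is enough to pay for one step of an induction on scales. In~\cite{DGS}, the corresponding step takes $e^{C\xi}$ scales.

In Section~\ref{sec-upper} we prove the upper bound, working in the continuum. A level line cuts a domain into a string of smaller domains in which the field is lower by $\ep$. We show that a suitable $O(\ep)$-dimensional measure of size grows by at most a universal factor under this operation. Iterating with $\ep$ a large multiple of $1/\xi$ produces short paths.

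Several of our tools are borrowed. The use of circuits at independent scales and the form of the induction come from~\cite{DGS}. Stringing circuits along a path follows Gwynne and Miller~\cite{GM-local}. Shifting the field by bump functions is a standard device for the LQG metric (see, e.g.,~\cite{DG-unique}), and different values of $\xi$ were compared along a geodesic in~\cite{GP}. Iterated level lines are used in~\cite{ASW} to build local sets.

\subsection{Notational conventions}

The letters $c,C$ denote positive universal constants which may change from line to line. A subscript, as in $C_L$, indicates dependence on a parameter. The constants $C_0,C_1,C_2\ge1$ are universal and fixed. We write $a\asymp b$ if $ca\le b\le Ca$, and $a^\pm=\max(\pm a,0)$. Ranges of scales such as $k\in[K+1,2K]$ consist of integers. On $\Z^2$, diameters are taken in the sup norm.

A path \emph{across} a discrete annulus is a nearest-neighbor path in the annulus which joins its two boundaries. A \emph{circuit} in an annulus is a simple nearest-neighbor cycle in it which surrounds the hole.

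\section{Level set circuits at many scales}\label{sec-circuits}

We use the following result as a black box.

\begin{prop}[{\cite[Proposition 2.1]{DGS}}]\label{prop-DGS}
For all large enough $n$ and all $u>0$, the probability that $\A_n$ contains a circuit on which $h_n\ge-u$ is at least $1-e^{-cu^2}$.
\end{prop}

In this section and the next, $K$ is an integer larger than a suitable universal constant, $n\ge5K$, $h=h_n$, and $r_k=2^{n-k}$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the Cameron--Martin inner product and norm of $h$. Thus $\|\varphi\|^2$ is a constant multiple of the Dirichlet energy of $\varphi$. Set
\[
\mathcal V=B(0,0.8\cdot2^n),\qquad\Lambda=r_{5K}\Z^2\cap B(0,0.9\cdot2^n).
\]
For $y\in\mathcal V$, let $\hat y$ be a point of $\Lambda$ nearest to $y$. Let $M_k\varphi(y)$ be the average of $\varphi$ over $B(y,3r_k)\setminus B(y,2r_k)$.

Let $z\in\Lambda$ and $k\in[K+1,4K+1]$. On $B(z,r_k)$, write $h=\mathfrak h_k^z+\mathring h_k^z$, where $\mathfrak h^z_k$ is the harmonic extension of the boundary values. Then $\mathring h^z_k$ has the law of a translate of $h_{n-k}$. Moreover, as in~\cite[Lemma 3.4]{DGS},
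\begin{equation}\label{eq-indep}
\text{for fixed $z$, the restrictions }\mathring h_k^z|_{z+\A_{n-k}}\text{ are independent as $k$ varies.}
\end{equation}
Indeed, the $k$th restriction is determined by the values of $h$ outside $B(z,r_{k+1})$, while $\mathring h^z_{k+1}$ is independent of those values and determines the later restrictions.

Let $V_k(z)$ be the least $u\ge0$ such that $z+\A_{n-k}$ contains a circuit $\CC_k^+(z)$ on which $\mathring h_k^z\ge-u$ and a circuit $\CC_k^-(z)$ on which $\mathring h_k^z\le u$. Define
\begin{align*}
O_k(z)&=\max_{w\in B(z,3r_k/4),\ y\in B(z,r_k)}|\mathfrak h_k^z(w)-M_kh(y)|+|M_{k+1}h(z)-M_kh(z)|,\\
\Delta_k(z)&=O_k(z)+V_k(z).
\end{align*}
For $y\in\mathcal V$, put $\Delta_k(y)=\Delta_k(\hat y)$ and $\CC_k^\pm(y)=\CC_k^\pm(\hat y)$. The latter are circuits in $B(y,3r_k/4)\setminus B(y,r_k/3)$ of diameter at least $r_k$. By definition,
\begin{gather}
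h\ge M_kh(y)-\Delta_k(y)\ \text{ on }\CC_k^+(y),\qquad h\le M_kh(y)+\Delta_k(y)\ \text{ on }\CC_k^-(y),\label{eq-circ}\\
|M_kh(y')-M_kh(y)|\le2\Delta_k(y)\quad\text{for }y'\in B(y,3r_k/4).\label{eq-osc}
\end{gather}
A connected set $R\ni y$ of diameter at least $2r_k$ meets both circuits, so it satisfies
\begin{equation}\label{eq-sandwich}
\min_Rh-\Delta_k(y)\le M_kh(y)\le\max_Rh+\Delta_k(y).
\end{equation}

The next lemma is a variant of~\cite[Lemma 3.2]{DGS}.

\begin{lem}\label{lem-regular}
There is a universal $C_0$ such that the event
\[
G=\Big\{\sum_{k=K+1}^{4K+1}\Delta_k(z)\le C_0K\text{ for every }z\in\Lambda\Big\}
\]
has probability at least $1-2^{-K}$.
\end{lem}

\begin{proof}
Fix $z\in\Lambda$. The variables $V_k(z)$ are independent by~\eqref{eq-indep}, and have uniform Gaussian tails by Proposition~\ref{prop-DGS}. Hence $\PP[\sum_kV_k(z)>CK]\le2^{-20K}$ for large $C$.

Next regard $O_k(z)$ as a seminorm, evaluated at a deterministic function $\varphi$ in place of $h$. Let $\mathcal E_k$ be the Dirichlet energy of $\varphi$ in $R_k=B(z,4r_k)\setminus B(z,r_k/2)$. After subtracting a constant from $\varphi$, the Poincar\'e inequality gives $\sum_{R_k}\varphi^2\le Cr_k^2\mathcal E_k$. By Cauchy--Schwarz, the averages appearing in $O_k(z)$ are bounded by $C\mathcal E_k^{1/2}$, and $M_k\varphi$ is $C\mathcal E_k^{1/2}/r_k$-Lipschitz on $B(z,r_k)$.

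The same two bounds hold for the harmonic extension on $B(z,3r_k/4)$. To see this, multiply $\varphi$ by a $C/r_k$-Lipschitz cutoff which vanishes on $B(z,2r_k/3)$ and equals $1$ on the boundary of $B(z,r_k)$. Comparison with this function shows that the harmonic extension has energy at most $C\mathcal E_k$. By the Poincar\'e inequality for the difference of the two functions, it also has squared $\ell^2$ norm at most $Cr_k^2\mathcal E_k$. Now apply the interior estimates for discrete harmonic functions.

These bounds and Dudley's entropy bound give $\E O_k(z)\le C$. Since the annuli $R_k$ have bounded overlap, they also show that $\sum_kO_k(z)$ is $C\sqrt K$-Lipschitz for $\|\cdot\|$. Gaussian concentration gives $\PP[\sum_kO_k(z)>CK]\le2^{-20K}$ for large $C$. Finally, take a union bound over the $O(2^{10K})$ points of $\Lambda$.
\end{proof}

Both halves of the proof of Theorem~\ref{thm-main} use the following elementary fact.

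\begin{lem}\label{lem-top}
Suppose that a connected planar set is covered by the interiors of finitely many Jordan curves. Then it is covered by the interiors of a subfamily of these curves whose union is connected.
\end{lem}

\begin{proof}
Take a minimal subcover. The intersection graph of its interiors is connected, and no interior contains another. Two disjoint Jordan curves have nested or disjoint interiors. So whenever two of these interiors meet, the corresponding curves meet.
\end{proof}

\section{Proof of the lower bound}\label{sec-lower}

\subsection{Setup and outline}

A \emph{chain} is a partition $\Pi$ of the vertex set of a path across $\A_n$ into non-empty \emph{pieces} of diameter at most $r_{3K}$. For a function $X$ on $B(0,2^n)$ and $\beta\ge1$, define the coarse-grained distance and its level by
\[
Z_\beta(X)=\min_\Pi\sum_{S\in\Pi}e^{\beta\max_SX},\qquad F_\beta(X)=\beta^{-1}\log Z_\beta(X).
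\]
We call the sum the \emph{cost} of $\Pi$. Note that $F_\beta(X)$ is non-decreasing in $X$ and non-increasing in $\beta$, and that $X\le F_\beta(X)$ along an optimal path. The main estimate of this section is the following.

\begin{prop}\label{prop-key}
For $L\ge1$ and $\xi\ge1$,
\[
\PP[F_\xi(h)\le L]\le e^{-cL^2}+C_L\,\xi^2/K .
\]
\end{prop}

By a fixed rule, choose an optimal chain, and a maximum point $z_S$ of $X$ in each of its pieces. Let $\mu_{X,\beta}$ be the probability measure with mass $e^{\beta X(z_S)}/Z_\beta(X)$ at each $z_S$. Write $H(\mu)=-\sum_z\mu(z)\log\mu(z)$. The locally Lipschitz function $F$ agrees at each point with one of finitely many analytic functions of the form $\beta^{-1}\log\sum e^{\beta X(z)}$. Consequently, for any $X$ and $v$,
\begin{equation}\label{eq-deriv}
\partial_tF_\beta(X+tv)=\int v\,d\mu_{X+tv,\beta}\ \text{ for a.e.\ }t,\qquad
\partial_\beta F_\beta(X)=-\frac{H(\mu_{X,\beta})}{\beta^2}\ \text{ for a.e.\ }\beta.
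\end{equation}

By the second identity, if $F_\beta$ stays bounded for $\beta\in[\xi,2\xi]$, then the entropy is $O(\xi)$ on average. To prove Proposition~\ref{prop-key}, we show that it is also at least of order $K/\xi$. Section~\ref{sec-ties} explains how a scale produces entropy, provided that it carries a circuit on which the field is bounded below. Section~\ref{sec-good} finds many such scales around a typical point of $\mu$. For this we add to $h$ a multiple of its average over scales, and differentiate in the coefficient. Section~\ref{sec-CM} combines the two steps, and Section~\ref{sec-induct} contains the induction.

\subsection{Ties and entropy}\label{sec-ties}

This subsection is deterministic. A \emph{box} is a pair $b=(x,k)$ with $k\in[K+1,2K]$ and $x\in\mathcal V\cap(r_k/32)\Z^2$. With $r=r_k$, put
\[
\Core_b=B(x,r/32),\qquad\In_b=B(x,r/8),\qquad\Out_b=B(x,3r)\setminus B(x,r/6).
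\]
We measure a tie at $b$ by $J_b(\mu)=\min\{\mu(\In_b),\mu(\Out_b)\}$.

\begin{lem}\label{lem-entropy}
Every probability measure $\mu$ on $\A_n$ satisfies $\sum_bJ_b(\mu)\le CH(\mu)$.
\end{lem}

\begin{proof}
Translate the dyadic grids by a common uniform vector in $[0,2^n]^2$. Let $H_k$ be the entropy of the $\mu$-masses of the squares of side $r_k$. Then $0\le H_k\le H_{k+1}\le H(\mu)$.

Given $b=(x,k)$, with probability at least $1/4$ the set $B(x,3r_k)$ lies in a single square $S$ of side $r_{k-4}$. Each subsquare $S'$ of side $r_{k+5}$ misses either $\In_b$ or $\Out_b$, so $\mu(S')\le\mu(S)-J_b$. If $J_b>0$, it follows that
\[
\sum_{S'\subset S}\mu(S')\log\frac{\mu(S)}{\mu(S')}\ge\mu(S)\log\frac{\mu(S)}{\mu(S)-J_b}\ge J_b .
\]
The sum of the left side over $S$ is $H_{k+5}-H_{k-4}$, and each $S$ accounts for boundedly many $x$. Hence $\sum_xJ_{(x,k)}\le C\,\E[H_{k+5}-H_{k-4}]$, the expectation being over the translation. Now sum over $k$.
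\end{proof}

For each box, fix $C/r$-Lipschitz functions $f_b,g_b$ with values in $[0,1]$ as follows.
\begin{itemize}
\item $g_b=1$ on $B(x,r/16)$, and $g_b=0$ outside $B(x,r/10)$.
\item $f_b=1$ on $B(x,r)\setminus B(x,r/4)$, and $f_b=0$ outside $B(x,2r)\setminus B(x,r/5)$.
\end{itemize}
Pieces have diameter at most $2^{-K}r$. So a piece which meets $\Core_b$ lies in $\{g_b=1\}$, one which meets $\{g_b>0\}$ lies in $\In_b$, and one which meets $\{f_b>0\}$ lies in $\Out_b$.

Given $L_1,L_2\ge1$, say that $b$ is \emph{enclosed} for $X$ if $B(x,r)\setminus B(x,r/4)$ contains a circuit on which $X\ge-L_2$. Put $T=L_1+L_2$ and
\[
\Psi_b(X)=\big(J_b(\mu_{X,\beta})+2^{-K}\mu_{X,\beta}(\Out_b)\big)\mathbf 1_{\{|F_\beta(X)|\le L_1+1\}}.
\]
Each vertex lies in $O(K)$ of the sets $\Out_b$. Lemma~\ref{lem-entropy} therefore gives
\begin{equation}\label{eq-Psi}
\sum_b\Psi_b(X)\le C\big(H(\mu_{X,\beta})+1\big)\mathbf 1_{\{|F_\beta(X)|\le L_1+1\}}.
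\end{equation}

To create a tie, we lower the field slightly in $\In_b$, so that optimal chains gain something by going there. We then raise the field in $\Out_b$ until this gain is used up.

\begin{lem}\label{lem-tie}
Suppose that $|F_\beta(X)|\le L_1$ and that $b$ is enclosed for $X$. Let $X^t=X+tf_b-g_b/\beta$. Then
\[
\mu_{X,\beta}(\Core_b)\le C\Psi_b(X)+C\beta\int_0^T\Psi_b(X^t)\,dt .
\]
\end{lem}

\begin{proof}
We drop the subscripts $b$ and $\beta$, and put $p=\mu_X(\Core)$. If $\mu_X(\Out)\ge p/10$, then $p\le10\Psi(X)$. Assume from now on that $\mu_X(\Out)<p/10$. Using the optimal chain for $X$, we get
\begin{equation}\label{eq-gain}
Z(X^{1/\beta})/Z(X)\le1-(1-e^{-1})p+(e-1)\mu_X(\Out)\le1-2p/5 .
\end{equation}

On the other hand, $Z(X^T)\ge Z(X)$. Indeed, a chain which avoids $\{g>0\}$ costs at least as much for $X^T$ as for $X$. Any other chain meets the enclosing circuit, where $X^T\ge L_1\ge F(X)$. Since $t\mapsto Z(X^t)$ is continuous and non-decreasing, there is $\tau\in[1/\beta,T]$ with $Z(X^\tau)=Z(X)$, and
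\begin{equation}\label{eq-window}
F(X)-1/\beta\le F(X^t)\le F(X)\qquad\text{for }t\in[1/\beta,\tau].
\end{equation}

Fix $t\in[1/\beta,\tau]$. Let $\Pi$ be the optimal chain for $X^t$, with marked points $z_S$ and masses $p_S=\mu_{X^t}(z_S)$. The cost of $\Pi$ for $X$ is at least $Z(X)\ge Z(X^t)$. When we pass from $X^t$ to $X$, the cost of a piece meeting $\{g>0\}$ is multiplied by at most $e$. Since $\beta t\ge1$, the cost of any other piece $S$ is multiplied by at most $e^{-\min_Sf}\le1-\frac12\min_Sf$. It follows that
\[
\tfrac12\sum_{S\in\Pi}p_S\min_Sf\le(e-1)\mu_{X^t}(\In).
\]
Also $\sum_Sp_S\min_Sf\le\mu_{X^t}(\Out)$, and $f$ oscillates by at most $C2^{-K}$ on each piece. With~\eqref{eq-window}, this gives
\[
\int f\,d\mu_{X^t}\le4J(\mu_{X^t})+C2^{-K}\mu_{X^t}(\Out)\le C\Psi(X^t).
\]
By~\eqref{eq-gain} and~\eqref{eq-deriv}, we conclude that
\[
\frac{2p}5\le\log\frac{Z(X^\tau)}{Z(X^{1/\beta})}=\beta\int_{1/\beta}^\tau\int f\,d\mu_{X^t}\,dt\le C\beta\int_0^T\Psi(X^t)\,dt.\qedhere
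\]
\end{proof}

\subsection{Existence of many enclosed boxes}\label{sec-good}

Let $\chi$ be a $C2^{-n}$-Lipschitz function with values in $[0,1]$ which equals $1$ on $\mathcal V$ and vanishes on the boundary of $B(0,2^n)$. Extending functions by zero, define
\[
\mathsf M\varphi=\frac\chi K\sum_{k=K+1}^{2K}M_k\varphi,\qquad X_\lambda=h+\lambda\mathsf Mh .
\]
Convolution with a probability measure does not increase the Dirichlet energy or the $\ell^2$ norm. By the Poincar\'e inequality, $\|\mathsf M\varphi\|\le C\|\varphi\|$. We can therefore fix a universal $\lambda_0\in(0,1/2]$ such that
\begin{equation}\label{eq-inverse}
\mathsf S_\lambda:=(1+\lambda\mathsf M)^{-1}\text{ has operator norm at most $2$ for all }\lambda\in[0,\lambda_0].
\end{equation}
Fix $L,\xi\ge1$ and consider the event
\[
E=G\cap\{\A_n\text{ contains a circuit on which }h\ge-L\}\cap\{F_\xi(h)\le L\}.
\]

\begin{lem}\label{lem-good}
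There are $L_1,L_2\ge1$, depending only on $L$, such that on $E$ there is a set $\mathcal G\subset\A_n$ with the following properties for all $\beta\ge\xi$.
\begin{enumerate}
\item $|F_\beta(X_\lambda)|\le L_1$ for all $\lambda\in[0,\lambda_0]$.
\item For $z\in\mathcal G$ and $\lambda\in[0,\lambda_0]$, we have $X_\lambda\ge-L_2$ on $\CC_k^+(z)$ for at least $3K/4$ values of $k\in[K+1,2K]$.
\item $\lambda_0^{-1}\int_0^{\lambda_0}\mu_{X_\lambda,\beta}(\mathcal G)\,d\lambda\ge1/2$.
\end{enumerate}
\end{lem}

\begin{proof}
By~\eqref{eq-sandwich}, we have $\mathsf Mh\ge-L-C_0$ on the circuit in the definition of $E$, and every chain meets this circuit. Likewise, $\mathsf Mh\le L+C_0$ on the optimal path for $F_\xi(h)$. This proves the first assertion with $L_1=2L+C_0$.

In the rest of the proof, $j$ and $k$ range over $[K+1,2K]$. For $z\in\A_n$, put
\[
m(z)=\frac1K\sum_k(M_kh(z))^-,\qquad a_k=M_kh(z)-\Delta_k(z).
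\]
By~\eqref{eq-circ}, $h\ge a_k$ on $\CC_k^+(z)$. Let $y\in\CC_k^+(z)$. For $j\le k$, \eqref{eq-osc} gives $M_jh(y)\ge M_jh(z)-2\Delta_j(z)$. For $j>k$, \eqref{eq-sandwich} with $R=\CC_k^+(z)$ gives $M_jh(y)\ge a_k-\Delta_j(y)$. Averaging over $j$, we get $\mathsf Mh(y)\ge-m(z)-3C_0-a_k^-$. As $\lambda\le1/2$,
\begin{equation}\label{eq-ridge}
X_\lambda\ge a_k-\tfrac12\big(m(z)+3C_0+a_k^-\big)\qquad\text{on }\CC_k^+(z).
\end{equation}

Suppose that $z$ is in the support of $\mu_{X_\lambda,\beta}$. The optimal path meets each $\CC_k^+(z)$, and $X_\lambda\le L_1$ along it. So~\eqref{eq-ridge} gives $a_k^+\le L_1+\frac12(m(z)+3C_0)$ for every $k$. Hence
\[
\mathsf Mh(z)=\frac1K\sum_k(M_kh(z))^+-m(z)\le L_1+3C_0-\tfrac12m(z).
\]
Insert this into~\eqref{eq-deriv} to get
\[
-2L_1\le F_\beta(X_{\lambda_0})-F_\beta(X_0)\le\lambda_0(L_1+3C_0)-\frac12\int_0^{\lambda_0}\!\!\int m\,d\mu_{X_\lambda,\beta}\,d\lambda .
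\]
By Markov's inequality, the third assertion holds for
\[
\mathcal G=\{z\in\A_n:m(z)\le W\},\qquad W=4(L_1+3C_0)+8L_1/\lambda_0 .
\]
If $z\in\mathcal G$, then $K^{-1}\sum_ka_k^-\le W+C_0$. Thus $a_k^-\le4(W+C_0)$ for at least $3K/4$ values of $k$. By~\eqref{eq-ridge}, the second assertion holds with $L_2=8(W+C_0)$.
\end{proof}

\subsection{Change of measure}\label{sec-CM}

\begin{proof}[Proof of Proposition~\ref{prop-key}]
Take $L_1,L_2$ from Lemma~\ref{lem-good}. Fix $\lambda\in[0,\lambda_0]$ and $\beta\in[\xi,2\xi]$, and write $\mu=\mu_{X_\lambda,\beta}$. Adding the deterministic function
\[
v_{b,t}=\mathsf S_\lambda(tf_b-g_b/\beta)
\]
to $h$ turns $X_\lambda$ into $X_\lambda+tf_b-g_b/\beta$.
\medskip

\noindent\textit{Step 1: the densities.}
Put $N_b=|(h,\mathsf S_\lambda f_b)|+|(h,\mathsf S_\lambda g_b)|$. For $z\in\A_n$ and $k\in[K+1,2K]$, let $b_k(z)$ be the box of scale $k$ whose center is obtained by rounding both coordinates of $z$ down to multiples of $r_k/32$. Then $z\in\Core_{b_k(z)}$. The sequence $(b_k(z))_k$ is determined by its last term, so there are at most $C^K$ such sequences.

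The gradients of $f_{b_k(z)}$ and $g_{b_k(z)}$ are bounded by $C/r_k$ and supported in $B(z,3r_k)$. So the inner products between these functions at scales $j$ and $k$ are $O(2^{-|j-k|})$. By~\eqref{eq-inverse}, for each choice of signs, the Gaussian variable
\[
\sum_k\big(h,\mathsf S_\lambda(\pm f_{b_k(z)}\pm g_{b_k(z)})\big)
\]
has variance at most $CK$. A union bound over sequences and signs gives a universal $C_1$ for which the event
\[
G_\lambda=\Big\{\sum_kN_{b_k(z)}\le C_1K\text{ for all }z\in\A_n\Big\}
\]
has probability at least $1-2^{-K}$.

The Cameron--Martin formula reads $\E[\Upsilon(h+v)e^{-(h,v)-\|v\|^2/2}]=\E[\Upsilon(h)]$ for $\Upsilon\ge0$. For $t\in[0,T]$ we have $\|v_{b,t}\|\le CT$ and $|(h,v_{b,t})|\le TN_b$. Hence
\begin{equation}\label{eq-CM}
\E\big[\Psi_b(X_\lambda+tf_b-g_b/\beta);\,N_b\le4C_1\big]\le C_L\,\E[\Psi_b(X_\lambda)].
\end{equation}

\noindent\textit{Step 2: summing over boxes.}
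Call $b$ \emph{usable} if it is enclosed for $X_\lambda$ and $N_b\le4C_1$. If $X_\lambda\ge-L_2$ on $\CC_k^+(z)$, then this circuit encloses $b_k(z)$. So on $E\cap G_\lambda$, each $z\in\mathcal G$ has at least $K/2$ usable boxes $b_k(z)$. By Lemma~\ref{lem-tie}, then~\eqref{eq-CM}, then~\eqref{eq-Psi},
\begin{align}
\frac K2\,\E[\mu(\mathcal G);E\cap G_\lambda]
&\le\sum_b\E[\mu(\Core_b);\,E,\ b\text{ usable}]\notag\\
&\le C_L\,\beta\sum_b\E[\Psi_b(X_\lambda)]\notag\\
&\le C_L\,\xi\,\E\big[H(\mu)+1;\,|F_\beta(X_\lambda)|\le L_1+1\big].\label{eq-sum}
\end{align}

\noindent\textit{Step 3: averaging over the parameters.}
Average~\eqref{eq-sum} over $\lambda\in[0,\lambda_0]$ and $\beta\in[\xi,2\xi]$. By Lemma~\ref{lem-good}, the average of the left side is at least $\frac K2(\frac12\PP[E]-2^{-K})$. For the right side, \eqref{eq-deriv} and monotonicity in $\beta$ show that for every function $X$,
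\[
\frac1\xi\int_\xi^{2\xi}H(\mu_{X,\beta})\mathbf 1_{\{|F_\beta(X)|\le L_1+1\}}\,d\beta\le8\xi(L_1+1).
\]
Therefore $\PP[E]\le C_L\xi^2/K$. Proposition~\ref{prop-DGS} and Lemma~\ref{lem-regular} bound the probability that one of the first two events in the definition of $E$ fails.
\end{proof}

\subsection{Inductive argument}\label{sec-induct}

The following lemma compares LFPP with the coarse-grained distance. It takes the place of~\cite[Lemma 3.7]{DGS}.

\begin{lem}\label{lem-induct}
There is a universal $q_0\in(0,1)$ with the following property. Suppose that $R>0$ and $\PP[\mathsf D_m\ge R]\ge q_0$ for all $m\in[n-4K-1,n-3K-2]$. Then with probability at least $1-2^{1-K}$,
\[
\mathsf D_n\ge\tfrac12Re^{-8C_0\xi}Z_\xi(h).
\]
\end{lem}

\begin{proof}
For $z\in\Lambda$ and $k\in[3K+1,4K]$, consider the event that every path across $z+\A_{n-k-1}$ has LFPP length at least $R$ for the field $\mathring h^z_{k+1}$. By~\eqref{eq-indep}, the probability that it fails for at least half of the values of $k$ is at most $2^K(1-q_0)^{K/2}$. Choose $q_0$ so that this is at most $2^{-20K}$. Then with probability at least $1-2^{1-K}$, such a failure occurs for no $z\in\Lambda$, and $G$ holds. We work on this event.

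For each $z\in\Lambda$, we can choose $k=k(z)\in[3K+1,4K]$ for which the above event holds and $\Delta_k(z)+\Delta_{k+1}(z)\le4C_0$. Then $\mathfrak h_{k+1}^z\ge M_kh(z)-4C_0$ on $z+\A_{n-k-1}$, while $h\le M_kh(z)+4C_0$ on $\CC^-_k(z)$. So every path across $z+\A_{n-k-1}$ has LFPP length, for the field $h$, at least
\begin{equation}\label{eq-cross}
Re^{-8C_0\xi}\exp\Big(\xi\max_{\CC_k^-(z)}h\Big).
\end{equation}

Let $P$ be a path across $\A_n$ of LFPP length $\mathsf D_n$, and put $t_0=0$. Given $t_i$, let $z_i=\widehat{P(t_i)}$, $k_i=k(z_i)$ and $\CC_i=\CC_{k_i}^-(z_i)$. Let $t_{i+1}$ be the first later time at which $P$ is outside $B(z_i,r_{k_i}/2)$, and stop if there is no such time. For each $i$ but the last, $P$ crosses $z_i+\A_{n-k_i-1}$ during $[t_i,t_{i+1})$. It crosses the last annulus too, at some other time. By~\eqref{eq-cross},
\[
Re^{-8C_0\xi}\sum_i e^{\xi\max_{\CC_i}h}\le2\mathsf D_n .
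\]

The interiors of the circuits $\CC_i$ cover $P$. By Lemma~\ref{lem-top}, some of these circuits form a connected set and surround both endpoints of $P$. This set contains a vertex in each component of $\Z^2\setminus\A_n$, so it contains a path across $\A_n$. Each $\CC_i$ has diameter at most $r_{3K}$. Assigning each vertex of this path to a circuit containing it thus gives a chain. Hence $Z_\xi(h)\le\sum_ie^{\xi\max_{\CC_i}h}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm-main}]
Fix a universal $L\ge8C_0+2$ for which the terms $e^{-cL^2}$ in Propositions~\ref{prop-DGS} and~\ref{prop-key} are at most $(1-q_0)/2$. Then take $K=\lceil C\xi^2\rceil$, with $C$ so large that $C_L\xi^2/K+2^{1-K}\le(1-q_0)/2$. We claim that
\begin{equation}\label{eq-claim}
\PP\Big[\mathsf D_n\ge\exp\Big(\xi\Big(\frac n{5K}-L-1\Big)\Big)\Big]\ge q_0\qquad\text{for all }n\ge K-1 .
\end{equation}
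For $n<5K$, this follows from Proposition~\ref{prop-DGS}, which gives $\PP[\mathsf D_n\ge e^{-\xi L}]\ge q_0$.

Let $n\ge5K$, and assume~\eqref{eq-claim} for all smaller values. Then Lemma~\ref{lem-induct} applies with $R=\exp(\xi(\frac n{5K}-L-2))$. Together with Proposition~\ref{prop-key}, it shows that with probability at least $q_0$,
\[
\mathsf D_n\ge\tfrac12Re^{\xi(L-8C_0)}\ge e^\xi R .
\]
This proves~\eqref{eq-claim}. By~\eqref{eq-Q}, we get $Q(\xi)\ge1/(5K\log2)\ge c\,\xi^{-2}$.
\end{proof}

\section{Proof of the upper bound}\label{sec-upper}

\subsection{Setup and outline}

From now on, $\mathbb B(z,r)$ is an open Euclidean disc and $\mathbb D=\mathbb B(0,1)$. We let $h$ be a zero-boundary continuum GFF on $\mathbb D$, with covariance $-\log|z-w|+O(1)$ locally, and write $h_r(z)$ for its circle averages. A \emph{dyadic disc} is a disc $\mathbb B(z,r)$ with $r\in2^{-\mathbb N}$ and $z\in r\Z^2$. Its \emph{$\alpha$-weight} is $r^\alpha e^{\xi h_r(z)}$, and its \emph{$M$-dilate} is $\mathbb B(z,Mr)$. The following lemma is our only use of the LQG metric.

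\begin{lem}\label{lem-content}
Let $\alpha<\xi Q(\xi)$ and $M\ge1$. Almost surely, the following holds for each compact $\mathcal K\subset\mathbb D$ and each $d>0$. The total $\alpha$-weight is bounded away from zero over all families of dyadic discs in $\mathcal K$ whose $M$-dilates cover a curve of diameter at least $d$.
\end{lem}

\begin{proof}
Couple $h$ with a whole-plane GFF $\mathsf h$ so that $\mathsf h-h$ is harmonic in $\mathbb D$. Let $D$ be the LQG metric of $\mathsf h$ with parameter $\xi$. By~\cite[Theorem 1.7 and Propositions 1.8 and 1.9]{Pf}, there are constants $\mathfrak c_r=r^{\xi Q+o(1)}$ with the following property. If $K_1,K_2$ are disjoint non-trivial continua in a connected open set $U$, then for every $p>0$, uniformly in $r$ and $z$,
\begin{equation}\label{eq-Pf}
\PP\Big[t^{-1}\le\frac{D(z+rK_1,z+rK_2;z+rU)}{\mathfrak c_re^{\xi\mathsf h_r(z)}}\le t\Big]=1-O(t^{-p})\qquad\text{as }t\to\infty .
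\end{equation}
Here the third argument of $D$ is the set in which paths must stay.

Apply the upper bound in~\eqref{eq-Pf} to the long crossings of four overlapping rectangles around $\mathbb B(0,M)$, and use the Borel--Cantelli lemma. We find that a.s.\ there is $\Xi<\infty$ such that for each dyadic disc $\mathbb B(z,r)\subset\mathcal K$, some Jordan curve in $\mathbb B(z,4Mr)$ surrounds $\mathbb B(z,Mr)$ and has $D$-diameter at most $\Xi r^\alpha e^{\xi h_r(z)}$.

Given a family as in the statement, pass to a finite subcover and apply Lemma~\ref{lem-top}. We obtain a subset of $\mathbb B(0,5M)$ of Euclidean diameter at least $d$, whose $D$-diameter is at most $\Xi$ times the total weight. The $D$-diameters of such sets are bounded away from zero, by the lower bound in~\eqref{eq-Pf} for finitely many pairs of disjoint closed discs.
\end{proof}

We will build covers of arbitrarily small weight with $\alpha$ of order $1/\xi$. Fix a small $\delta>0$ and set
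\begin{equation}\label{eq-param}
\ep=\pi\delta/2,\qquad\sigma=2^{11}\delta,\qquad s=3\sigma .
\end{equation}
We assume that $\sigma\le1/144$, so that $16s^2\le\sigma$. It is essential that the constants $c,C$ below do not depend on $\delta$.

We recall the level line coupling of Schramm and Sheffield~\cite{SS}, in the form given in~\cite[Theorems 1.1.1--1.1.3 and Section 2]{WW}. Let $\rho_L,\rho_R>-2$. Consider a GFF in the upper half-plane with boundary values $-\frac\pi2(1+\rho_L)$ on $\R_-$ and $\frac\pi2(1+\rho_R)$ on $\R_+$. It determines a simple continuous curve from $0$ to $\infty$, called its level line, which is an SLE$_4(\rho_L;\rho_R)$ with force points $0^-,0^+$. Given the curve, the restrictions of the field to the complementary components are independent GFFs. Their boundary values are $-\frac\pi2$ on the left side of the curve, $\frac\pi2$ on its right side, and unchanged on $\R$.

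Let $\St=\R\times(0,\pi)$. A \emph{cell} is a Jordan domain $U$ with $\overline U\subset\mathbb D$, together with a conformal map $f:\St\to U$. Its \emph{bottom}, \emph{top}, \emph{ends} and \emph{axis} are the images of $\R$, $\R+i\pi$, $\pm\infty$ and $\R+i\pi/2$. Its \emph{size} is
\[
\Phi(U)=\int_\R|f'(x+i\pi/2)|^s\,dx .
\]
Precomposing $f$ with a real translation, or with $z\mapsto i\pi-z$, changes neither the axis nor the size.

Suppose that, given $U$ and everything explored before it, $h|_U$ is a GFF with boundary value $v$ on the bottom and either $v$ or $v+\ep$ on the top. We then say that $U$ has \emph{height} $v$. Transfer $h-v+\ep-\frac\pi2$ to the half-plane using $f^{-1}$ and $z\mapsto-e^{-z}$. Its boundary values correspond to
\begin{equation}\label{eq-rho}
\rho_L=-\delta,\qquad\rho_R\in\{-2+\delta,\,-2+2\delta\}.
\end{equation}
Let $\eta$ be its level line, drawn in $\overline\St$. The law of $\eta$ is invariant under real translations and does not depend on $f$.

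The \emph{contact set} of $U$ is $f(\eta\cap\R)$. The \emph{children} of $U$ are the images under $f$ of the components of $\St\setminus\eta$ adjacent to intervals of $\R\setminus\eta$. Each child is bounded by an arc of $f(\eta)$, with boundary value $v-\ep$, and an arc of $f(\R)$, with boundary value $v$. We declare the former arc to be its bottom. Each child is then a cell of height $v-\ep$, so the construction can be iterated.

In Section~\ref{sec-SLE} we estimate how close $\eta$ comes to $\R$. In Section~\ref{sec-cells} we deduce that the expected total size grows by at most a universal factor in each generation, and that contact sets are negligible. Section~\ref{sec-iterate} concludes the proof.

\subsection{A uniform boundary estimate for the level line}\label{sec-SLE}

For $x\in\R$, put $d(x)=\dist(x,\eta)\in[0,\pi]$. Boundary hitting exponents for SLE$_\kappa(\rho)$ with fixed weights were computed by Miller and Wu~\cite{MW}. We need a bound whose constant is uniform as $\delta\to0$.

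\begin{lem}\label{lem-SLE}
We have $\E[d(0)^{\sigma-1}]\le C$.
\end{lem}

\begin{proof}
In the half-plane, it suffices to bound the same moment of the distance from $-1$ to the curve. The Loewner maps, driving function and force points satisfy
\[
\partial_tg_t=\frac2{g_t-W_t},\qquad dW=2\,dB+\sum_{j\in\{L,R\}}\frac{\rho_j\,dt}{W-V^j},\qquad dV^j=\frac{2\,dt}{V^j-W},
\]
where $B$ is a Brownian motion. Write $g=g_t(-1)$ and $g'=g_t'(-1)$. Up to the time $\zeta$ at which $-1$ is swallowed, define
\[
A=\frac{g'}{W-g},\qquad A_j=\frac{g'}{V^j-g}.
\]
These processes start at $1$ and satisfy $0<A_R\le A\le A_L$. By Schwarz reflection and the Koebe $1/4$ theorem, the distance from $-1$ to the curve is at least $1/\sup_{t<\zeta}A_L$.

It\^o's formula gives
\[
dA=-\frac{g'}{(W-g)^2}\,dW,\qquad dA_j=\frac{g'}{(W-g)^2}\,\frac{2\,dt}{W-V^j}.
\]
So $A_L$ increases, $A_R$ decreases, and $N=A+\frac{\rho_L}2A_L+\frac{\rho_R}2A_R$ is a local martingale. Moreover,
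\begin{equation}\label{eq-dAL}
dA_L=\frac{A_L}{2A(A_L-A)}\,d\langle N\rangle .
\end{equation}
Set
\[
Y=\max(A_L,4),\qquad Z=N+\tfrac\delta2Y=A+\tfrac{\rho_R}2A_R+\tfrac\delta2(Y-A_L),\qquad u=Z/Y .
\]
Then $0<u\le1$, and $u_0\le\delta$ by~\eqref{eq-rho}. At times when $Y$ increases, we have $Y=A_L\ge4$ and $A-1\le Z\le A$. If also $u\le1/4$, then $A\le Y/2$. So~\eqref{eq-dAL} yields
\begin{equation}\label{eq-qv}
d\langle N\rangle\ge uY\,\mathbf 1_{\{u\le1/4\}}\,dY .
\end{equation}

Let $\psi(u)=1+\sqrt u+u/\delta$ and $\Theta=Y^{1-\sigma}\psi(u)$. The finite variation part of $d\Theta$ is
\[
Y^{-\sigma}\Big[(1-\sigma)\psi(u)+\Big(\frac\delta2-u\Big)\psi'(u)\Big]dY-\frac18Y^{-1-\sigma}u^{-3/2}\,d\langle N\rangle .
\]
By~\eqref{eq-qv} and $\sigma/\delta=2^{11}$, this is at most
\[
Y^{-\sigma}\Big[2-2^{11}u+\frac\delta{4\sqrt u}-\frac{\mathbf 1_{\{u\le1/4\}}}{8\sqrt u}\Big]dY .
\]
The bracket is negative for $u>1/4$. For $u\le1/4$ it is at most $2-2^{11}u-1/(16\sqrt u)$, as $\delta\le1/4$. This is negative too: consider $u\ge2^{-10}$ and $u<2^{-10}$ separately. Hence $\Theta$ is a positive local supermartingale on $[0,\zeta)$. Since $\Theta_0\le12$, $\Theta\ge Y^{1-\sigma}$ and $Y$ is non-decreasing, we get $\E[\sup_{t<\zeta}Y^{1-\sigma}]\le12$.
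\end{proof}

\subsection{Subdividing a cell}\label{sec-cells}

For a cell $U$ and $w\in U$, let $\mathbb B_w$ be a dyadic disc which contains $w$ and has radius between $\frac18\dist(w,\partial U)$ and $\frac14\dist(w,\partial U)$. If $U$ has height $v$, then
\begin{equation}\label{eq-Whitney}
\text{the average of $h$ on $\partial\mathbb B_w$ is Gaussian, with mean $\le v+\ep$ and variance $\le C$.}
\end{equation}
Here and throughout this subsection, probabilities are conditional on $U$ and on everything explored before it. Our goal is the following lemma.

\begin{lem}\label{lem-cell}
There are universal constants $C_2$ and $M$ such that the following holds for a cell $U$ of height $v$ and finite size.
\begin{enumerate}
\item The expected sum of the sizes of its children is at most $C_2\Phi(U)$.
\item Let $\alpha>s$. Almost surely, the contact set can be covered by the $M$-dilates of dyadic discs in $U$ of arbitrarily small total $\alpha$-weight.
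\end{enumerate}
\end{lem}

No regularity of $\partial U$ is needed, thanks to the next estimate. Its proof is the classical argument for integral means of univalent functions; see~\cite[Chapter 8]{Pom}.

\begin{lem}\label{lem-means}
Suppose that $\Phi(U)<\infty$, and let $I(y)=\int_\R|f'(x+iy)|^s\,dx$. Then $I(y)\le Cy^{-\sigma}\Phi(U)$ for $y\in(0,\pi/2]$.
\end{lem}

\begin{proof}
By the distortion theorem, $|f''/f'|\le4/y$ at height $y\le\pi/2$. Also, $|f'|^s$ and its first two derivatives are bounded by a multiple of $|f'(x+i\pi/2)|^s$, locally uniformly in $y$. We may therefore integrate the identity $\Delta|f'|^s=s^2|f''/f'|^2|f'|^s$ over $x$, which gives
\[
(\log I)''\le I''/I\le16s^2/y^2\le\sigma/y^2 .
\]
Since $|(\log I)'(\pi/2)|\le C$ and $I(\pi/2)=\Phi(U)$, two integrations prove the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-cell}]
\textit{Step 1: the children.}
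Let $J$ be a component of $\R\setminus\eta$ and let $\Omega$ be the adjacent component of $\St\setminus\eta$. Take a conformal map $\phi:\St\to\Omega$ with $\phi(\R)=J$. By reflection, $\phi$ extends to a univalent map on $\{|\operatorname{Im}z|<\pi\}$. For $t\in\R$, put $x=\phi(t)$ and $w=\phi(t+i\pi/2)$. The Koebe theorems give
\[
|\phi'(t+i\pi/2)|\asymp\phi'(t)\asymp d(x),\qquad|w-x|\le Cd(x),\qquad\dist(w,\partial\St)\ge\dist(w,\partial\Omega)\ge cd(x).
\]
So $w$ and $x+id(x)/2$ are at bounded hyperbolic distance in $\St$, and the values of $|f'|$ at these two points are comparable. Changing variables from $t$ to $x$, we get
\[
\Phi(f(\Omega))=\int_\R|(f\circ\phi)'(t+i\pi/2)|^s\,dt\le C\int_J|f'(x+id(x)/2)|^s\,d(x)^{s-1}\,dx .
\]
Sum over $J$, and recall that $d(x)$ has the same law as $d(0)$. By Lemmas~\ref{lem-means} and~\ref{lem-SLE}, the expected sum of the sizes is at most
\[
C\,\E\big[d(0)^{s-1}I(d(0)/2)\big]\le C\Phi(U)\,\E[d(0)^{2\sigma-1}]\le C\Phi(U).
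\]

\noindent\textit{Step 2: the contact set.}
For a dyadic interval $J$ of length $2^{-m}\le1$, let $z_J$ be the point at height $2^{-m}$ above its midpoint, and put $\ell_J=2^{-m}|f'(z_J)|$. The radius of $\mathbb B_{f(z_J)}$ is comparable to $\ell_J$. Let $\mathcal J_m$ be the set of dyadic intervals of length $2^{-m}$ which meet $\eta$. By Lemma~\ref{lem-SLE}, each interval of this length belongs to $\mathcal J_m$ with probability at most $C2^{-m(1-\sigma)}$. By distortion and Lemma~\ref{lem-means},
\[
\E\sum_{J\in\mathcal J_m}\ell_J^s\le C2^{-m(1-\sigma)}\,2^{m(1-s)}I(2^{-m})\le C2^{-m\sigma}\Phi(U).
\]
Since $s/6=\sigma/2$, it follows that a.s.
\begin{equation}\label{eq-summable}
\sum_{m\ge0}\sum_{J\in\mathcal J_m}(2^{m/6}\ell_J)^s<\infty .
\end{equation}

Let $x\in\eta\cap\R$, and let $J_m\in\mathcal J_m$ be nested intervals containing $x$. By~\eqref{eq-summable}, $2^{m/6}\ell_{J_m}\to0$. So infinitely many terms of this sequence are at least as large as all later terms. For each such index $m$,
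\[
|f(x)-f(z_{J_m})|\le C\sum_{m'\ge m}\ell_{J_{m'}}\le C\ell_{J_m}.
\]
Thus for a universal $M$ and every $m_0$, the $M$-dilates of the discs $\mathbb B_{f(z_J)}$ with $J\in\bigcup_{m\ge m_0}\mathcal J_m$ cover the contact set.

There are $O(r^{-2})$ dyadic discs of radius $r$ in $\mathbb D$. By~\eqref{eq-Whitney} and the Borel--Cantelli lemma, a.s.\ there is $\Xi<\infty$ such that $e^{\xi h_r(z)}\le\Xi r^{s-\alpha}$ whenever $\mathbb B(z,r)=\mathbb B_w$ for some $w\in U$. The $\alpha$-weight of our cover is then at most $C\Xi\sum_{m\ge m_0}\sum_{J\in\mathcal J_m}\ell_J^s$. By~\eqref{eq-summable}, this tends to zero as $m_0\to\infty$.
\end{proof}

\subsection{Iteration}\label{sec-iterate}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm-main}]
As $Q$ is non-increasing, we may assume that $\xi$ is large. Choose $\delta$ so that $\ep=\log(2C_2)/\xi$. Then $s\le C/\xi$ by~\eqref{eq-param}. It suffices to show that $\xi Q(\xi)\le\alpha$ for each $\alpha>s$.
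\medskip

\noindent\textit{Step 1: the initial cell.}
We use the Miller--Sheffield coupling of $h$ with CLE$_4$; see~\cite[Theorem 1.2.1]{WW} and~\cite{ASW}. The loop around the origin bounds a Jordan domain $U_0$ with $\overline{U_0}\subset\mathbb D$. Given $U_0$ and a sign, $h|_{U_0}$ is a GFF with constant boundary value $\pm\pi$.

Let $\varphi:\mathbb D\to U_0$ be conformal. Since $U_0$ has finite area, we can choose $\theta$, as a function of $U_0$, with $\int_{-1}^1|\varphi'(te^{i\theta})|^2dt<\infty$. Make $U_0$ a cell whose axis is the image of this diameter. By H\"older's inequality,
\[
\Phi(U_0)\le C\int_{-1}^1|\varphi'(te^{i\theta})|^s(1-t^2)^{s-1}\,dt<\infty .
\]
We condition on $U_0$ and the sign from now on.
\medskip

\noindent\textit{Step 2: covering the axes.}
Let $\mathcal U_j$ be the $j$th generation of descendants of $U_0$. These cells have height at most $\pi-j\ep$, and Lemma~\ref{lem-cell} gives
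\[
\E\sum_{U\in\mathcal U_j}\Phi(U)\le C_2^j\Phi(U_0).
\]
After increasing $M$ by a universal factor, the axis of a cell $U$ is covered by the $M$-dilates of the discs $\mathbb B_{f(m+i\pi/2)}$, $m\in\Z$. By distortion, the sum of the $s$th powers of their radii is at most $C\Phi(U)$. By~\eqref{eq-Whitney}, the expected total $\alpha$-weight of these discs over all $U\in\mathcal U_j$ is at most
\[
C_\xi\,(C_2e^{-\xi\ep})^j\,\Phi(U_0)=C_\xi2^{-j}\Phi(U_0).
\]
So this total weight tends to zero a.s.\ as $j\to\infty$.
\medskip

\noindent\textit{Step 3: assembling a curve.}
For each $j$, there is a curve $\Gamma_j$ in $\overline{U_0}$ between the ends of $U_0$ which, apart from these two points, lies in the union of the axes of generation $j$ and the contact sets of earlier generations. We prove this for all cells at once, by induction on $j$. For $j=0$, take the axis. For the inductive step, start with $f(\eta)$, and replace each arc which bounds a child by the curve already constructed in that child. The result is continuous, because only finitely many children have diameter larger than any given positive number.

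Let $3d$ be the distance between the ends of $U_0$. Then $\Gamma_j$ has a subcurve of diameter at least $d$ which avoids both ends. There are only countably many contact sets. By Lemma~\ref{lem-cell} and Step~2, we can therefore cover curves of diameter at least $d$ by the $M$-dilates of dyadic discs in $\overline{U_0}$ of arbitrarily small total $\alpha$-weight. By Lemma~\ref{lem-content}, $\alpha\ge\xi Q(\xi)$.
\end{proof}

\end{document}
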